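\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\at}{\mathrm{at}}
\newcommand{\ph}{\mathrm{ph}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\curl}{curl}

\begin{document}

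\title{The Lifshitz Formula for the Casimir Energy of Spin-Boson and
Anharmonic Crystals and Multiscale Analysis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two macroscopic pieces of a cubic crystal are considered, whose atoms are
coupled to the quantized radiation field through their dipole moments.
According to Lifshitz, their interaction energy at large distance depends
on the atoms only through the static dielectric constant. Microscopic
derivations of this law have relied on harmonic atoms or on formal
expansions. Here it is proven for two-level atoms with coupling below an
explicit threshold, and for electrons of arbitrary charge in a uniformly
convex anharmonic potential. The result covers parallel plates and bodies
of general shape, at fixed density. The dielectric constant is constructed
along a sequence of infrared-regular systems. The soft photons are a
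marginal perturbation at every step, and the sequence converges because a
parity symmetry removes their leading contribution.
\end{abstract}

\section{Introduction}

Casimir predicted in 1948 that two parallel mirrors in vacuum attract each
other \cite{Casimir}. Lifshitz \cite{Lifshitz} extended this prediction to
real materials. His formula, together with its later version for bodies of
arbitrary shape \cite{KK,EGJK}, is the standard to which measurements of
dispersion forces are compared. At distances large on all atomic scales, it
expresses the interaction energy of two insulators by their shapes and a
single number, the static dielectric constant.

Lifshitz describes matter as a continuum with linear response. Real matter
consists of atoms with nonlinear response, and the vacuum fluctuations
acting on an atom are not small. It is therefore a basic question whether
his formula follows from a Hamiltonian of \textit{nonrelativistic quantum
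electrodynamics}. It cannot be obtained by adding the Casimir-Polder
energies \cite{CP} of pairs of atoms, because $n$-body forces contribute to
the leading order for all $n$.

For harmonic atoms the Hamiltonian is quadratic, and the formula was derived
in this case by Renne \cite{Renne}. Beyond that case there are the
diagrammatic argument of Dzyaloshinskii, Lifshitz, and Pitaevskii \cite{DLP}
and, for conductors at positive temperature, the analysis of Buenzli and
Martin \cite{BM}. Both use formal expansions. The mathematical literature
treats prescribed boundary conditions, see, e.g., \cite{FS}, or systems of
one or two atoms. Miyao and Spohn \cite{MS} computed the second cumulant for
two hydrogen atoms, Miyao \cite{Miyao} proved the $R^{-7}$ law for two
harmonic atoms, and Olivieri \cite{Olivieri} studied an approximate model of
an atom facing a wall. We know of no proof of the Lifshitz formula for a
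non-Gaussian model of matter.

The obstacle is an infrared problem. The retarded dipole interaction decays
like $|z|^{-4}$ in four-dimensional Euclidean space-time, so it just fails
to be integrable. Inside a crystal, every dyadic shell of photon momenta
thus acts with the same strength, however soft the photons are.

In the present paper we prove the Lifshitz formula for crystals of two-level
atoms and of anharmonic oscillators, see Theorem~\ref{main}. The guiding
idea comes from the work of Bach, Ballesteros, K\"onenberg, and Menrath
\cite{BBKM} on the ground state of a single two-level atom with critical
infrared coupling, whose existence had been shown by Hasler and Herbst
\cite{HH}. Following Pizzo \cite{Pizzo}, they lower an infrared cutoff step
by step. They observe that parity forces the mean dipole moment to vanish at
each step, and that this removes the marginal term. We use the same
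mechanism for an unbounded number of atoms, with susceptibilities in place
of ground state projections.

A large crystal requires estimates that are uniform in the volume, and we
take the tools for them from statistical mechanics. The passage to a
log-concave auxiliary field is as in Bauerschmidt and Bodineau \cite{BB}.
Coupled Langevin equations were used for gradient fields by Funaki and Spohn
\cite{FuS}. The emergence of an effective dielectric constant is known for
classical dipole gases and gradient fields from Gaw\c{e}dzki and Kupiainen
\cite{GK} and Naddaf and Spencer \cite{NS}. Control of the nonlinear
response by $L^p$ estimates with $p$ near $2$, which go back to Meyers
\cite{Meyers}, appears in \cite{CS,AW}.

\subsection{The Model}

The atoms occupy a finite set $\Lambda\subset\ZZ^3$, and $\hbar=c=1$. An
atom has a Hamiltonian $H_\at$ and a dipole operator $P=(P_1,P_2,P_3)$. We
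consider two kinds of atoms, each with a coupling constant $g>0$.

\begin{itemize}
\item[(A)] \textit{Two-level atoms.} There is one transition for each
direction in space. On $(\CC^2)^{\otimes3}$,
\[
H_\at:=\sum_{i=1}^3\big(\sigma_3^{(i)}+1\big),\qquad P_i:=g\,\sigma_1^{(i)},
\]
with Pauli matrices $\sigma_\nu$. We set $\mu:=2$ and $\chi:=g^2$.

\item[(B)] \textit{Anharmonic oscillators.} On $L^2(\RR^3)$,
\[
H_\at:=-\tfrac12\Delta_q+V(q),\qquad P:=g\,q .
\]
Here $V\in C^3$ has bounded second and third derivatives, obeys
$\nabla^2V\ge\mu^2>0$, and is invariant under permutations and sign changes
of the coordinates. We set $\chi:=g^2/\mu^2$.
\end{itemize}

Let $\Pi_k:=1-kk^T/|k|^2$, and let $\Pi$ be the corresponding Fourier
multiplier. The photon Hilbert space is the bosonic Fock space over
$\{f\in L^2(\RR^3;\CC^3):k\cdot f(k)=0\}$, with vacuum $\Omega$, field
energy $H_\ph=d\Gamma(|k|)$, and field operators $\Phi(f)=a^*(f)+a(f)$.
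The ultraviolet cutoff is a real radial function
$\varphi\in C_c^\infty(\{|x|<\frac12\})$ with $\int\varphi=1$. We write
$\hat\varphi(k)=\int\varphi(x)e^{-ikx}dx$, denote the standard basis of
$\RR^3$ by $\be_i$, and set
\[
G_{x,i}(k):=(2\pi)^{-3/2}\,\hat\varphi(k)\sqrt{|k|/2}\;e^{-ikx}\,\Pi_k\be_i .
\]
The crystal is described by the multipolar Hamiltonian of molecular quantum
electrodynamics in the dipole approximation \cite{CT},
\begin{equation}\label{H}
H_\Lambda:=\sum_{x\in\Lambda}H_\at^{(x)}+H_\ph
+\sum_{x\in\Lambda}\sum_{i=1}^3P_{x,i}\,\Phi(G_{x,i}) .
\end{equation}

Define $\iota:\ell^2(\ZZ^3;\CC^3)\to L^2(\RR^3;\CC^3)$ by
$\iota q:=\sum_x\varphi(\cdot-x)q_x$. Then $\iota^*\iota=b:=\|\varphi\|_2^2$,
and $b_*:=\|\iota^*\Pi\iota\|\le b$. Throughout the paper we assume
\begin{equation}\label{stab}
b_*\,\chi<1 .
\end{equation}
The interaction in \eqref{H} is then form bounded with relative bound at
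most $\sqrt{b_*\chi}$, so $H_\Lambda$ is self-adjoint and bounded below.
Some condition of this kind is needed: if $V$ is harmonic and $b_*\chi>1$,
then $H_\Lambda$ is unbounded below for large cubes $\Lambda$.

For minimally coupled electrons, \eqref{stab} does not restrict the charge.
Consider
\begin{equation}\label{Hmin}
\sum_{x\in\Lambda}\Big[\tfrac12\big(p_x-gA(x)\big)^2+U(q_x)\Big]
+\tfrac{g^2}{2}\,\|(1-\Pi)\iota q\|_2^2+H_\ph ,
\end{equation}
where $A$ is the vector potential smeared with $\varphi$, and the middle
term is the Coulomb energy of the dipoles. Let $U$ be as in (B), with
$\nabla^2U\ge\lambda>0$. Conjugation by $\exp(ig\sum_xq_x\cdot A(x))$ and a
change of the photon phase turn \eqref{Hmin} into \eqref{H} with
$V=U+\frac12bg^2|q|^2$. Hence $b_*\chi\le bg^2/(\lambda+bg^2)<1$ for all $g$.

For a static electric field $F\in\RR^3$ we put
$E_\Lambda(F):=\inf\spec(H_\Lambda-F\cdot\sum_xP_x)$ and
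$E_\Lambda:=E_\Lambda(0)$. The polarizability of $\Lambda$ and the Casimir
energy of two disjoint sets are
\[
\alpha_\Lambda:=\lim_{t\to0}\frac{2\,(E_\Lambda-E_\Lambda(t\be_1))}{t^2},
\qquad
\Delta E(\Lambda_1,\Lambda_2):=E_{\Lambda_1\cup\Lambda_2}-E_{\Lambda_1}-E_{\Lambda_2}.
\]

\subsection{Main Theorem and Outline of its Proof}

The macroscopic theory is formulated in terms of the Fourier multiplier
$M(\xi)$ on $L^2(\RR^3;\CC^3)$ with symbol $(\xi^2+kk^T)/(\xi^2+|k|^2)$.
Given $\eps>1$ and disjoint open sets $O_1,O_2\subset\RR^3$, let
\[
M_{ij}:=\one_{O_i}M(\xi)\one_{O_j},\qquad
T_i:=\big((\eps-1)^{-1}+M_{ii}\big)^{-1}\quad\text{on }L^2(O_i;\CC^3).
\]
For $k\ge0$ let $\kappa:=\sqrt{\xi^2+k^2}$ and
$\kappa_\eps:=\sqrt{\eps\xi^2+k^2}$. The Fresnel coefficients are
\[
r_{\rm TE}:=\frac{\kappa-\kappa_\eps}{\kappa+\kappa_\eps},\qquad
r_{\rm TM}:=\frac{\eps\kappa-\kappa_\eps}{\eps\kappa+\kappa_\eps}.
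\]

\begin{theorem}\label{main}
Let the atoms be of type {\rm(A)} or {\rm(B)}, and assume \eqref{stab}.
There is a number $\eps\in(1,\infty)$ with the following properties.
\begin{itemize}
\item[\rm(i)] \textup{(Dielectric constant)} For
$\Lambda=\{x\in\ZZ^3:|x|<d\}$,
\[
\lim_{d\to\infty}\frac{\alpha_\Lambda}{|\Lambda|}=3\,\frac{\eps-1}{\eps+2}.
\]
\item[\rm(ii)] \textup{(General bodies)} Let $O_1,O_2$ be bounded open sets
with disjoint closures and boundaries of measure zero, and let
$\Lambda_i=\ZZ^3\cap dO_i$. Then
\[
\lim_{d\to\infty}d\,\Delta E(\Lambda_1,\Lambda_2)
=\frac1{2\pi}\int_0^\infty\log\det\big(1-T_1M_{12}T_2M_{21}\big)\,d\xi .
\]
\item[\rm(iii)] \textup{(Parallel plates)} Let $\Lambda_1$ and $\Lambda_2$
consist of the $x\in\ZZ^3$ with $|x_1|,|x_2|\le L$ and $-h\le x_3\le0$,
respectively $d\le x_3\le d+h$. If $d$, $L/d$, and $h/d$ tend to infinity in
any manner, then
\[
\frac{d^3\,\Delta E(\Lambda_1,\Lambda_2)}{4L^2}\longrightarrow
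\frac1{4\pi^2}\int_0^\infty\! d\xi\int_0^\infty\! k\,dk
\sum_{r\in\{r_{\rm TE},\,r_{\rm TM}\}}\log\big(1-r^2e^{-2\kappa}\big).
\]
\end{itemize}
\end{theorem}

Part (i) identifies $\eps$ as the static dielectric constant of the
interacting crystal. Parts (ii) and (iii) are the formulas of \cite{KK,EGJK}
and \cite{Lifshitz} with this $\eps$. The limit in (iii) is strictly
negative. The theorem is proven in Section~\ref{sec-main}.

We now outline the argument. After the photons are integrated out, the
dipoles interact through a kernel $W$. Proposition~\ref{energy} expresses
$\Delta E$ by the two-point function $K$ of the dipoles, so it suffices to
determine $K$ on the scale $d$.

We give the photons the mass $\rho_n=2^{-n}$ and put the crystal on a torus
of side $8^n$. The response of this infrared-regular system to a uniform
field defines a number $\chi_n$. The key estimate, Proposition~\ref{key},
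says that in any body and for any slowly varying field $F$,
\begin{equation}\label{outline}
K(1-\chi_nW)F\approx\chi_nF ,
\end{equation}
with a relative error $O(\rho_n^\gamma)$, $\gamma>0$. This implies
$|\chi_{n+1}-\chi_n|\le C\rho_n^\gamma$, and the limit determines $\eps$.

The kernel $N$ which restores the soft photons has a norm of order one for
every $n$. This is the sense in which it is marginal. Its action on the
fluctuations of the dipoles is nevertheless small, because its trace norm
per atom is small. Only its action on the mean polarization is of order one.
The symmetry makes the mean vanish at zero field, see Lemma~\ref{parity}.
What remains is linear in the applied field, up to a small error, and it is
exactly the term $\chi_nW$ in \eqref{outline}.

\subsection{Prospective Generalizations}

The proof uses the atom only through its symmetries, the existence of a
positive path measure, and Lemma~\ref{atom}. That lemma bounds the response
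uniformly in an arbitrary driving field. It can fail for general $N$-level
atoms, which we do not treat. We also do not go beyond the dipole
approximation, and we obtain no information on two-level atoms with
$b_*g^2\ge1$.

If $V$ is not even, the crystal may carry a spontaneous polarization. Its
field depends on the shape of the body, and we expect no shape-independent
$\eps$ in that case.

Our estimates are uniform in the inverse temperature $\beta\ge1$. They should
therefore also yield the thermal Lifshitz formula, in which the integral
over $\xi$ is replaced by a sum. We do not carry this out.

\section{The Sequence of Infrared-Regular Systems}

Section~\ref{sec-not} introduces the path measures and collects estimates on
a single atom and on the photon kernel. In Section~\ref{sec-sym} the
symmetry is used to linearize the response of the crystal, uniformly in its
size. The numbers $\chi_n$ are defined in Section~\ref{sec-seq}, and
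Section~\ref{sec-fur} relates the path measures to the ground state energy.

\subsection{Notation and Standard Results}\label{sec-not}

Let $\beta\in\NN$, $\TT:=\RR/\beta\ZZ$, and $\TT^*:=\frac{2\pi}\beta\ZZ$. We
write $\|\cdot\|_r$ for the norm of $L^r(\TT\times\Lambda;\CC^3)$, with
Lebesgue measure on $\TT$ and counting measure on $\Lambda$. Fields are real
unless stated otherwise. An operator commuting with time translations is a
family of matrices indexed by $\omega\in\TT^*$, whose traces we denote by
$\tr$. Constants $C$ depend only on the atom and on $\varphi$.

Let $\nu$ be the law of the periodic path $P(t)$ in the Feynman-Kac
representation of $\Tr e^{-\beta H_\at}$. In case (A) the components are
independent. Each is $g\sigma(t)$, where $\sigma$ flips between $\pm1$ at
rate one and is conditioned to be periodic. In case (B) we have $P=gq$, and
$q$ has a density proportional to $e^{-\int V(q)dt}$ with respect to the
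Brownian loop measure. Define
\[
\cL_\at(\phi):=\log\int e^{\la\phi,P\ra}d\nu,\qquad
\Gamma(t):=\sum_{j\in\ZZ}\frac\mu2\,e^{-\mu|t+j\beta|}.
\]
Then $\int_\TT\Gamma=1$. The gradient $\cL_\at'(\phi)$ and the Hessian
$\cL_\at''(\phi)$ are the mean and the covariance of $P$ under the tilted
measure $\nu_\phi\propto e^{\la\phi,P\ra}\nu$.

\begin{lemma}\label{atom}
For all $\phi,v\in L^2(\TT;\RR^3)$ and $2\le r\le4$,
\begin{align}
|\cL_\at''(\phi;s,t)|&\le\chi\,\Gamma(s-t),\label{a1}\\
\|\cL_\at'(\phi+v)-\cL_\at'(\phi)-\cL_\at''(\phi)v\|_2^2&\le C\|v\|_r^r,\label{a2}\\
\mathrm{Var}_{\nu_\phi}\Big(\int_\TT P_1\,dt\Big)&\ge C^{-1}\beta\,e^{-C\|\phi\|_1/\beta}.\label{a3}
\end{align}
In particular, $\cL_\at''(\phi)$ has norm at most $\chi$ on every $L^r$.
\end{lemma}

\begin{proof}
Given \eqref{a1}, it suffices to prove \eqref{a2} for $r=4$. Indeed, split
$v=v_1+v_2$ with $v_1=v\one_{|v|\le1}$. The part $v_2$ changes the vector on
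the left by at most $2\chi\|v_2\|_2$, and
$\|v_1\|_4^4+\|v_2\|_2^2\le\|v\|_r^r$.

\textit{Case} (A). We treat one component. The weights $A_{ab}$ of the paths
from $a$ to $b$ along an arc of length $l$ form the time-ordered exponential
of $\left(\begin{smallmatrix}g\phi&1\\1&-g\phi\end{smallmatrix}\right)$.
Hence $\det A=1$. Flipping all spins and using the Cauchy-Schwarz inequality,
we see that $A_{++}A_{--}$ is at least its value $\cosh^2l$ at $\phi=0$.
Therefore
\begin{equation}\label{cross}
\tanh^2l\le\frac{A_{+-}A_{-+}}{A_{++}A_{--}}\le1 .
\end{equation}
The points $s,t$ cut $\TT$ into arcs of lengths $l$ and $\beta-l$, with
matrices $A$ and $B$. The law of $(\sigma(s),\sigma(t))$ is proportional to
$z_{ab}=A_{ab}B_{ba}$. Let $y^2:=z_{+-}z_{-+}/(z_{++}z_{--})$, so that
$\tanh l\tanh(\beta-l)\le y\le1$. The covariance of the two spins is
nonnegative and equals
\[
\frac{4(z_{++}z_{--}-z_{+-}z_{-+})}{(\sum z_{ab})^2}\le\frac{1-y}{1+y}
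\le\frac{\cosh(\beta-2l)}{\cosh\beta}\le\Gamma(l).
\]
This proves \eqref{a1}, which is a case of the inequality in \cite{DSS}.

Next, condition on $\sigma$ outside $(s-l,s+l)$. By \eqref{cross}, flipping
one boundary spin changes the odds of $\sigma(s)$ by a factor between
$\tanh^2l$ and $\coth^2l$. So the covariance of $\sigma(s)$ with a bounded
function $Y$ of the outside spins is at most $Ce^{-2l}\|Y\|_\infty$. If three
points have maximal distance $D$, one of them has distance at least $D/2$
from the other two. The third cumulant is thus bounded by $Ce^{-D}$. Taylor's
formula and Young's inequality give \eqref{a2} for $r=4$.

For \eqref{a3}, condition on the spins at integer times. The pieces of the
path become independent. The law of the piece on $[j,j+1]$ is at least
$\exp(-2g\int_j^{j+1}|\phi|)$ times its law at $\phi=0$. The conditional
variance of $\int_j^{j+1}\sigma$ is therefore at least $C^{-1}$ times this
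factor. Summing over $j$ and using Jensen's inequality gives \eqref{a3}.

\textit{Case} (B). The law of $q$ under $\nu_\phi$ is the unique invariant
measure of
\[
dq=\big(\partial_t^2q-\nabla V(q)+g\phi\big)d\tau+\sqrt2\,dB ,
\]
where $B$ is a cylindrical Brownian motion, see \cite[Ch.~8]{DPZ}. Take the
stationary solutions $q$ for $\phi$ and $q+z$ for $\phi+v$, driven by the
same $B$. Then $\partial_\tau z=\partial_t^2z-az+gv$, with a symmetric matrix
$a(\tau,t)\ge\mu^2$. The propagator of this equation is dominated pointwise
by $e^{\tau(\partial_t^2-\mu^2)}$. Hence $|z|\le g\mu^{-2}\,\Gamma*|v|$. Since
$g\,\EE z=\cL_\at'(\phi+v)-\cL_\at'(\phi)$, we obtain \eqref{a1}.

Let $u$ be the stationary solution with $a$ replaced by $\nabla^2V(q)$. Then
$z-u$ solves the equation for $u$ with a source bounded by $C|z|^2$. So
$\|z-u\|_2\le C\|v\|_4^2$. As $u$ is linear in $v$, this proves \eqref{a2}.

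Finally, let $D:=\int(\partial_1V(q)-g\phi_1)dt$. Shifting $q$ by a constant
shows that $\EE D=0$, that $\EE D^2=\EE\int\partial_1^2V\le C\beta$, and that
$\EE[D\int q_1]=\beta$. The Cauchy-Schwarz inequality gives \eqref{a3}.
\end{proof}

For a photon mass $0\le\rho\le1$ we define on $\ell^2(\ZZ^3;\CC^3)$
\[
W_\rho(\omega):=\iota^*\,\frac{|k|^2\,\Pi_k}{\omega^2+|k|^2+\rho^2}\,\iota ,
\qquad W:=W_0 .
\]
This is the convolution with a real symmetric matrix $W_\rho(\omega;x)$. The
symbol $W_\rho$ also denotes the resulting operator on functions of $(t,x)$.
Let $Y_m(x):=e^{-|m||x|}/(4\pi|x|)$. Away from $x=0$, the kernel of $M(\xi)$
is $M(\xi;x)=(\xi^2-\nabla\otimes\nabla)Y_\xi(x)$.

\begin{lemma}\label{kernel}
There is a constant $c_0$ such that
\begin{equation}\label{k1}
0\le W_\rho(\omega)\le\min(b_*,C\omega^{-2}),\quad
\|\partial_\omega W_\rho(\omega)\|\le C/\rho,\quad
\|W_\rho\|_{L^4\to L^4}\le c_0 .
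\end{equation}
This holds with time in $\TT$ or in $\RR$ and, for $\rho>0$, also for the
periodization of $W_\rho$ on a spatial torus. Moreover,
\begin{equation}\label{k2}
|W_\rho(\omega;x)|\le\frac{Ce^{-\rho|x|/2}}{(1+|x|)^3},\qquad
\sum_x|W(\omega;x)-W_\rho(\omega;x)|^2\le C\rho^3 ,
\end{equation}
and for $|x|>1$,
\begin{equation}\label{k3}
W(\omega;x)=-\vartheta(\omega)M(\omega;x),\qquad
\vartheta(\omega):=\Big(\int\varphi(y)e^{\omega y_1}dy\Big)^2\le Ce^{|\omega|}.
\end{equation}
\end{lemma}

\begin{proof}
The first two bounds in \eqref{k1} follow from the symbol. Periodization
only restricts the continuous lattice symbol to a finite set. By Mikhlin's
theorem, $k_ik_j/(\omega^2+|k|^2+\rho^2)$ is an $L^4(\RR^4)$ multiplier,
uniformly in $\rho$. For $\rho>0$ it is continuous, so it is a multiplier
with the same bound on all tori \cite{deLeeuw}. Infinite spatial period and
$\rho=0$ follow by taking limits. Since $\iota$ is bounded from $\ell^r$ to
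$L^r$ for all $r$, the third bound follows.

The kernel is $\varphi*\varphi*(\nabla\otimes\nabla-\Delta)Y_m$ with
$m^2=\omega^2+\rho^2$, which gives the first bound in \eqref{k2}. The second
holds because the multipliers for $\rho$ and $0$ differ by at most
$\rho^2/(|k|^2+\rho^2)$, whose squared $L^2$ norm is $C\rho^3$. Finally,
\eqref{k3} is the mean value property for solutions of $\Delta u=\omega^2u$.
\end{proof}

We call a real self-adjoint trace class operator $\sW$ on
$L^2(\TT\times\Lambda;\CC^3)$ \textit{admissible} if $0\le\sW\le b_*$ and
$\|\sW\|_{L^4\to L^4}\le c_0$. This property is preserved by restriction to
subsets of $\Lambda$, by direct sums, and by convex combinations. By
\eqref{stab} and the Riesz-Thorin theorem we can fix $p\in(2,4]$ such that
all admissible operators obey
\begin{equation}\label{p}
\chi\,\|\sW\|_{L^p\to L^p}\le\tfrac12(1+b_*\chi)<1 .
\end{equation}

For admissible $\sW$ and a source $f\in L^2$ we set
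\begin{equation}\label{Z}
Z_\sW(f):=\int e^{\frac12\la P,\sW P\ra+\la f,P\ra}\,d\nu^{\otimes\Lambda}(P).
\end{equation}
Let $m_\sW(f)$ and $K_{\sW,f}$ be the mean and the covariance of $P$ in the
associated probability measure, and let $K_\sW:=K_{\sW,0}$. This measure is a
marginal of
\begin{equation}\label{joint}
Z_\sW(f)^{-1}\,e^{\la\psi,P\ra}\,d\nu^{\otimes\Lambda}(P)\,dN_{f,\sW}(\psi),
\end{equation}
where $N_{f,\sW}$ is Gaussian with mean $f$ and covariance $\sW$. Given
$\psi$, the atoms are independent with laws $\nu_{\psi_x}$. Given $P$, the
field $\psi$ is Gaussian with mean $f+\sW P$ and covariance $\sW$. We write
$\cL(\psi):=\sum_x\cL_\at(\psi_x)$.

We realize $\psi$ as a stationary process in an auxiliary time $\tau\in\RR$.
With a cylindrical Brownian motion $B$ on $L^2(\TT\times\Lambda;\RR^3)$, let
\[
(\cR u)(\tau):=\int_{-\infty}^\tau e^{\tau'-\tau}u(\tau')\,d\tau',\qquad
\Xi(\tau):=\sqrt2\int_{-\infty}^\tau e^{\tau'-\tau}dB(\tau') ,
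\]
and $\tn{u}_r:=\sup_\tau(\EE\|u(\tau)\|_r^r)^{1/r}$. Then $\cR$ is a
contraction in these norms, and $\tn{D\Xi}_2^2=\Tr D^*D$ for Hilbert-Schmidt
operators $D$.

\begin{lemma}\label{cov}
Let $\sW$ be admissible. Then $Z_\sW(f)$ is finite, and
\begin{equation}\label{covb}
0\le K_{\sW,f}\le(\chi^{-1}-\sW)^{-1}\le C .
\end{equation}
The equation
\begin{equation}\label{fix}
\psi=f+\sW\,\cR\,\cL'(\psi)+\sW^{1/2}\,\Xi
\end{equation}
has a unique solution with $\tn\psi_2<\infty$, and each $\psi(\tau)$ has the
law of $\psi$ under \eqref{joint}.
\end{lemma}

\begin{proof}
By Lemma~\ref{atom}, $\frac\chi2\|\psi\|_2^2-\cL(\psi)$ is convex. Together
with \eqref{stab}, this shows that $Z_\sW(f)=\int e^{\cL}dN_{f,\sW}$ is
finite.

Suppose first that $\sW$ has finite rank, and write $\psi=f+\sW^{1/2}\zeta$.
The quadratic form
\[
\|\zeta\|_2^2-\chi\|f+\sW^{1/2}\zeta\|_2^2+\la f,(\chi^{-1}-\sW)^{-1}f\ra
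\]
has minimum zero in $\zeta$ for each $f$, so it is jointly convex. Marginals
of log-concave functions are log-concave \cite{Prekopa}. Hence
$\log Z_\sW(f)-\frac12\la f,(\chi^{-1}-\sW)^{-1}f\ra$ is concave, which is
\eqref{covb}.

The right side of \eqref{fix} is a contraction with constant $b_*\chi$. For
finite rank, \eqref{fix} is the stationary Langevin equation for the strictly
convex potential $\frac12\|\zeta\|_2^2-\cL(f+\sW^{1/2}\zeta)$, and the claim
on the law is classical. In general, replace $\sW$ by its spectral
truncations. The solutions of \eqref{fix}, the measures, and the concave
functions above all converge.
\end{proof}

We note three consequences. The map $m_\sW$ is Lipschitz on $L^2$. We have
$m_\sW(f)=\EE\,\cL'(\psi(\tau))$. The covariance of $\cL'(\psi(\tau))$ is at
most $K_{\sW,f}$, because $\cL'(\psi)$ is a conditional mean of $P$.

\subsection{Linear Response Due to the Symmetry}\label{sec-sym}

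The Hamiltonian $H_\Lambda$ commutes with the product of the atomic parities
and $(-1)^{\mathcal N}$, where $\mathcal N$ is the photon number. For one
two-level system this is the symmetry of \cite{BBKM}. On paths it acts by
$P\mapsto-P$, and it survives every change of the kernel.

\begin{lemma}\label{parity}
For every admissible $\sW$ we have $m_\sW(0)=0$.
\end{lemma}

\begin{proof}
Both $\nu$ and $\la P,\sW P\ra$ are invariant under $P\mapsto-P$.
\end{proof}

\begin{proposition}[Linear Response]\label{lin}
For admissible $\sW$ and $f\in L^p$,
\begin{equation}\label{linb}
\|m_\sW(f)\|_p\le C\|f\|_p,\qquad \|m_\sW(f)-K_\sW f\|_2\le C\|f\|_p^{p/2}.
\end{equation}
If $\psi^0$ solves \eqref{fix} with source $0$, then
\begin{equation}\label{rep}
K_\sW f=\EE\big[\cL''(\psi^0)u\big],\qquad\text{where}\quad
u=f+\sW\cR\,\cL''(\psi^0)u .
\end{equation}
\end{proposition}

\begin{proof}
Let $\psi^0+v$ solve \eqref{fix} with source $f$. Then
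\[
v=f+\sW\cR\big(\cL'(\psi^0+v)-\cL'(\psi^0)\big).
\]
By \eqref{p} the right side is also a contraction for $\tn\cdot_p$. Hence
$\tn v_p\le C\|f\|_p$. Lemma~\ref{parity} gives
\[
m_\sW(f)=\EE\big[\cL'(\psi^0+v)-\cL'(\psi^0)\big],
\]
and the first bound follows. By \eqref{a2}, summed over the sites,
\[
\tn{\cL'(\psi^0+v)-\cL'(\psi^0)-\cL''(\psi^0)v}_2\le C\|f\|_p^{p/2}.
\]
Subtracting the equations for $v$ and $u$ yields
$\tn{v-u}_2\le b_*\chi\tn{v-u}_2+C\|f\|_p^{p/2}$. Therefore
$\|m_\sW(f)-\EE[\cL''(\psi^0)u]\|_2\le C\|f\|_p^{p/2}$. Since $p>2$ and $u$
is linear in $f$, the expectation is the derivative of $m_\sW$ at zero,
which is $K_\sW f$.
\end{proof}

\subsection{The Sequence of Susceptibilities}\label{sec-seq}

For $n\in\NN$ we set $\rho_n:=2^{-n}$ and $\ell_n:=8^n$. Let $\sW_n$ be the
periodization of $W_{\rho_n}$ on the torus $Q_n:=\ZZ^3/\ell_n\ZZ^3$. It is
admissible. The matrices $\sW_n(\omega)$ and $K_{\sW_n}(\omega)$ commute with
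translations and with the cubic group. So they act on constant vector fields
as multiplication by numbers $w_n(\omega)\ge0$ and $c_n(\omega)\ge0$, which
are even in $\omega$. We define
\begin{equation}\label{chin}
\chi_n(\omega):=\frac{c_n(\omega)}{1+w_n(\omega)c_n(\omega)} .
\end{equation}
This is the response of a dipole to the sum of the applied field and the
mean field of the crystal. It depends on $\beta$.

\begin{lemma}\label{chi}
For all $n\in\NN$ and $\omega\in\TT^*$,
\[
0\le\chi_n(\omega)\le\chi,\qquad\chi_n(0)\ge C^{-1},\qquad
|\chi_n(\omega)-\chi_n(0)|\le C|\omega|/\rho_n .
\]
\end{lemma}

\begin{proof}
By \eqref{covb}, $c_n\le(\chi^{-1}-w_n)^{-1}$, which is the first claim.

Consider \eqref{joint} with $f=0$. By Lemma~\ref{parity}, \eqref{covb}, and
\eqref{k1},
\[
\EE\|\psi\|_2^2=\Tr(\sW_n+\sW_nK_{\sW_n}\sW_n)\le C\beta|Q_n| .
\]
Translation invariance gives $\EE\|\psi_x\|_1\le C\beta$ for every $x$. Now
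$\beta|Q_n|c_n(0)$ is the variance of $\sum_x\int P_{x,1}dt$. It is at least
the mean of the conditional variance given $\psi$. So \eqref{a3} and Jensen's
inequality give $c_n(0)\ge C^{-1}$, and the second claim follows.

Conjugation by $e^{i\omega t}$ preserves operator norms. It changes $\sW_n$
by at most $C|\omega|/\rho_n$, by \eqref{k1}, and $\cL''(\psi^0)$ by at most
$C|\omega|$, by \eqref{a1}. We extend \eqref{rep} linearly to complex $f$ and
apply the resolvent identity to the equation for $u$. This gives
\[
\|e^{-i\omega t}K_{\sW_n}e^{i\omega t}-K_{\sW_n}\|\le C|\omega|/\rho_n .
\]
Thus $c_n$ and $w_n$ both change by at most $C|\omega|/\rho_n$ between $0$
and $\omega$. The third claim follows from \eqref{chin}.
\end{proof}

\subsection{Further Estimates}\label{sec-fur}

From now on $W$ also denotes the restriction of $W$ to $\TT\times\Lambda$.

\begin{lemma}\label{FK}
For every finite $\Lambda$ and $F\in\RR^3$,
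\[
E_\Lambda(F)=|\Lambda|\inf\spec(H_\at)-\lim_{\beta\to\infty}\beta^{-1}\log Z_W(F).
\]
\end{lemma}

\begin{proof}
Let $\widetilde W$ be the admissible operator on $[0,\beta]\times\Lambda$
with kernel
\[
\int\frac{d^3k}{(2\pi)^3}\,\hat\varphi(k)^2\,\Pi_k\,e^{ik(x-y)}\,
\frac{|k|}2\,e^{-|k||s-t|}.
\]
Let $(u_j)$ be an orthonormal basis for the atoms. The Feynman-Kac formula
for linearly coupled fields, see \cite[Ch.~14]{Spohn} and \cite{HHL}, reads
\[
\sum_j\big\la u_j\otimes\Omega,\,e^{-\beta(H_\Lambda-F\cdot\sum P_x)}\,
u_j\otimes\Omega\big\ra=\big(\Tr e^{-\beta H_\at}\big)^{|\Lambda|}Z_{\widetilde W}(F).
\]
The left side is the Laplace transform of a measure on the spectrum. The
semigroup preserves positivity in the representation in which the dipoles
and the fields $\Phi(G_{x,i})$ are multiplication operators. We choose $u_1$
strictly positive. Vectors bounded in modulus by a multiple of
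$u_1\otimes\Omega$ are dense, so the support of the measure contains
$E_\Lambda(F)$. This proves the lemma with $\widetilde W$ in place of $W$.

The kernel of $N:=W-\widetilde W$ is obtained from that of $\widetilde W$ by
replacing $e^{-|k||s-t|}$ with
\[
\frac{u_k(s)v_k(t)+v_k(s)u_k(t)}{1-e^{-\beta|k|}},\qquad
u_k(s):=e^{-|k|s},\quad v_k(s):=e^{-|k|(\beta-s)} .
\]
We have $\|u_k\|_r=\|v_k\|_r\le|k|^{-1/r}$ and
$(1-e^{-\beta|k|})^{-1}\le1+|k|^{-1}$. Hence $\Tr|N|\le C_\Lambda$ and
$|\la m,Nm\ra|\le C_\Lambda\|m\|_p^2$, with $C_\Lambda$ independent of
$\beta$. Along the segment from $\widetilde W$ to $W$, the derivative of
$\log Z$ is $\frac12\Tr(NK_{\sW,F})+\frac12\la m_\sW(F),Nm_\sW(F)\ra$. By
\eqref{covb} and \eqref{linb} this is $O(\beta^{2/p})=o(\beta)$.
\end{proof}

For $\Lambda=\Lambda_1\cup\Lambda_2$, let $W^\times$ be the part of $W$ which
connects $\Lambda_1$ and $\Lambda_2$. For $0\le s\le1$ we put
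\[
W^s:=W-(1-s)W^\times,\qquad K^s:=K_{W^s}.
\]
Then $W^s$ is a convex combination of $W$ and a direct sum of restrictions
of $W$. So it is admissible.

\begin{proposition}[Energies]\label{energy}
The limit defining $\alpha_\Lambda$ exists, and
\begin{align}
\alpha_\Lambda&=\lim_{\beta\to\infty}
\big\la\one_\Lambda\be_1,K_W(0)\one_\Lambda\be_1\big\ra_{\ell^2},\label{en1}\\
\Delta E(\Lambda_1,\Lambda_2)&=-\lim_{\beta\to\infty}\frac1{2\beta}
\sum_{\omega\in\TT^*}\int_0^1\tr\big(W^\times(\omega)K^s(\omega)\big)\,ds .\label{en2}
\end{align}
\end{proposition}

\begin{proof}
Let $a_\beta$ be the inner product in \eqref{en1}. Integrating \eqref{linb}
gives
\[
\big|\beta^{-1}\log\big(Z_W(t\be_1)/Z_W(0)\big)-\tfrac12a_\beta t^2\big|
\le C|\Lambda||t|^{1+p/2}.
\]
By Lemma~\ref{FK}, every limit point $a$ of the bounded sequence $a_\beta$
obeys $E_\Lambda-E_\Lambda(t\be_1)=\frac12at^2+O(|t|^{1+p/2})$. This proves
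\eqref{en1}.

The partition function for $W^0$ is the product of those of $\Lambda_1$ and
$\Lambda_2$. By Lemma~\ref{parity},
$\partial_s\log Z_{W^s}(0)=\frac12\Tr(W^\times K^s)$. Now \eqref{en2} follows
from Lemma~\ref{FK}.
\end{proof}

\section{Convergence of the Sequence of Susceptibilities}

Section~\ref{sec-not2} introduces the macroscopic scaling. In
Section~\ref{sec-key} we compare an arbitrary body with copies of the
infrared-regular system, which gives Proposition~\ref{key}. From it we
deduce in Section~\ref{sec-main} the convergence of $\chi_n$
(Theorem~\ref{conv}), the scaling limit of the two-point function
(Theorem~\ref{hom}), and Theorem~\ref{main}.

\subsection{Notation}\label{sec-not2}

Let $J_d:\ell^2(\ZZ^3;\CC^3)\to L^2(\RR^3;\CC^3)$ be the isometry
$(J_dq)(y):=d^{3/2}q_{\lfloor dy\rfloor}$, and let $\bar b:=(2b+1)/3$.

The lattice symbol of $W(\omega)$ is the sum over $G\in2\pi\ZZ^3$ of
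\[
\hat\varphi(k+G)^2\,\frac{|k+G|^2\,\Pi_{k+G}}{\omega^2+|k+G|^2}.
\]
Let $d\to\infty$ and $d\omega\to\xi$, and replace $k$ by $k/d$ with $k\ne0$.
The term $G=0$ tends to the symbol of $1-M(\xi)$. The other terms tend to
$\sum_{G\ne0}\hat\varphi(G)^2\Pi_G=\frac23(b-1)$, by cubic symmetry and
Poisson's summation formula. The symbols are bounded by $b_*$. Testing on
Schwartz functions with compactly supported Fourier transform, we obtain
\begin{equation}\label{Wlim}
J_dW(\omega)J_d^*\longrightarrow\bar b-M(\xi)\quad\text{strongly.}
\end{equation}
The case $\xi=0$ shows that $\bar b\le b_*$.

For disjoint open sets $O_1,O_2$ with union $O$, we define on $L^2(O;\CC^3)$
\[
M^\times:=M_{12}+M_{21},\qquad
\cK^s(\xi):=\big((\eps-1)^{-1}+M_{11}+M_{22}+sM^\times\big)^{-1}.
\]
We extend $\cK^s(\xi)$ by zero to $L^2(\RR^3;\CC^3)$. The value of $\eps$ is
fixed in \eqref{epsdef} below.

\subsection{Key Estimates}\label{sec-key}

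The first lemma shows that a change of the kernel acts as a mean field, up
to an error governed by its trace norm.

\begin{lemma}\label{change}
Let $\sW$ and $\sW'$ be admissible and $N:=\sW-\sW'$. Let $f'\in L^p$,
$y:=K_{\sW'}f'$, and $f:=f'-Ny\in L^p$. Then, for all $\delta>0$,
\[
\|K_\sW f-y\|_2\le C\delta^{-1}(\Tr|N|)^{1/2}
+C\delta^{p/2-1}\big(\|f\|_p+\|f'\|_p\big)^{p/2}.
\]
\end{lemma}

\begin{proof}
Put $m':=m_{\sW'}(\delta f')$. Let $\psi'$ solve \eqref{fix} for
$(\sW',\delta f')$, and let $\psi$ solve it for $(\sW,\delta f'-Nm')$. Then
\[
\psi-\psi'=\sW\cR\big(\cL'(\psi)-\cL'(\psi')\big)
+N\cR\big(\cL'(\psi')-m'\big)+\big(\sW^{1/2}-\sW'^{1/2}\big)\Xi .
\]
The first term has norm at most $b_*\chi\tn{\psi-\psi'}_2$. The field
$\cL'(\psi')-m'$ is centered and has covariance at most $C$. So the squared
norm of the second term is at most $C\Tr N^2\le C\Tr|N|$. The squared norm of
the third is $\Tr(\sW^{1/2}-\sW'^{1/2})^2$, which is at most $\Tr|N|$ by the
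Powers-St{\o}rmer inequality \cite{PS}. It follows that
\begin{equation}\label{mf}
\|m_\sW(\delta f'-Nm')-m'\|_2\le\chi\tn{\psi-\psi'}_2\le C(\Tr|N|)^{1/2}.
\end{equation}

Here the symmetry enters, through Proposition~\ref{lin}. Without it, $m'$
would contain a part independent of $\delta$, on which $N$ is not small. With
it, we have
\[
\|m'-\delta y\|_2\le C\|\delta f'\|_p^{p/2},\qquad
\|m_\sW(\delta f)-\delta K_\sW f\|_2\le C\|\delta f\|_p^{p/2}.
\]
Since $m_\sW$ is Lipschitz and $N$ is bounded, we may replace $m'$ by
$\delta y$ in \eqref{mf} at the cost of the first of these errors. We then
use the second and divide by $\delta$.
\end{proof}

An \textit{$n$-region} is a subset $X$ of $\Lambda_1$ or of $\Lambda_2$ which
is a disjoint union of lattice cubes with $\ell_n^3$ sites each. We identify
each cube with $Q_n$. Let $\sW_X$ be the direct sum of one copy of $\sW_n$
for each cube and the restriction of $W^s$ to $\Lambda\setminus X$. It is
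admissible.

\begin{lemma}\label{trace}
For every $n$-region $X$, we have $\Tr|W^s-\sW_X|\le C\beta|X|\rho_n^{3/4}$.
\end{lemma}

\begin{proof}
Write $N:=W^s-\sW_X$, $\rho:=\rho_n$, and $\ell:=\ell_n=\rho^{-3}$. The entry
$N(\omega;x,y)$ vanishes unless $x$ or $y$ lies in $X$. Fix a cube $Q$ of
$X$. By \eqref{k2}, the entries with exactly one index in $Q$ have a sum of
squares at most
\[
C\sum_{x\in Q,\;y\notin Q}(1+|x-y|)^{-6}\le C\ell^2 .
\]
For $x,y\in Q$ the entry is
\[
(W-W_\rho)(\omega;x-y)-\sum_{j\in\ZZ^3\setminus\{0\}}W_\rho(\omega;x-y+\ell j).
\]
The first term contributes at most $C\ell^3\rho^3$ to the sum of squares. The
terms with $|j|_\infty=1$ contribute at most $C\ell^2$, as before. The
remaining terms add up to at most $C\ell^{-3}$ for each $x,y$, since
$\rho\ell\ge1$. Altogether $\tr N(\omega)^2\le C|X|\rho^3$.

The matrix $N(\omega)$ has rank at most $6|X|$ and norm at most
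$C\omega^{-2}$. Hence $\tr|N(\omega)|\le C|X|\min(\rho^{3/2},\omega^{-2})$.
Summation over $\omega\in\TT^*$ gives the claim.
\end{proof}

\begin{proposition}[Local Response]\label{key}
Let $\gamma:=\frac38(1-\frac2p)>0$. For every $n$-region $X$, every unit
vector $\be\in\RR^3$, and all $s\in[0,1]$ and $\omega\in\TT^*$,
\[
\Big\|K^s(\omega)\big(1-\chi_n(\omega)W^s(\omega)\big)\one_X\be
-\chi_n(\omega)\one_X\be\Big\|_{\ell^2}\le C\rho_n^\gamma\,|X|^{1/2}.
\]
\end{proposition}

\begin{proof}
Let $F:=\one_X\be\cos\omega t$, and omit the argument $\omega$ of $c_n$,
$w_n$, and $\chi_n$. Under $\sW_X$ the cubes are independent of each other
and of the rest. So $\sW_XF=w_nF$ and $K_{\sW_X}F=c_nF$.

We apply Lemma~\ref{change} with $\sW=W^s$, $\sW'=\sW_X$, and
$f'=(1-\chi_nw_n)F$. By \eqref{chin} we have $y=\chi_nF$, and hence
$f=(1-\chi_nW^s)F$. By \eqref{p}, $\|f\|_p^p+\|f'\|_p^p\le C\beta|X|$. With
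Lemma~\ref{trace} this yields
\[
\|K^s(1-\chi_nW^s)F-\chi_nF\|_2
\le C(\beta|X|)^{1/2}\big(\delta^{-1}\rho_n^{3/8}+\delta^{p/2-1}\big).
\]
The function on the left is $\mathrm{Re}(e^{i\omega t}v)$, where $v$ is the
vector to be estimated. Its norm is at least $(\beta/2)^{1/2}\|v\|_{\ell^2}$.
We choose $\delta=\rho_n^{3/(4p)}$.
\end{proof}

\subsection{Main Results: The Dielectric Constant and the Casimir
Energy}\label{sec-main}

\subsubsection{Convergence of the Regularized Susceptibilities}

\begin{theorem}\label{conv}
For all $n,\beta\in\NN$,
\[
|\chi_{n+1}(0)-\chi_n(0)|\le C\rho_n^\gamma .
\]
In particular, $\chi_n(0)$ converges to a number
$\chi_\infty(\beta)\in[C^{-1},\chi]$, uniformly in $\beta$.
\end{theorem}

\begin{proof}
Let $X=\Lambda=\Lambda_1$ be a cube of side $\ell_{n+1}$. It is both an
$n$-region and an $(n+1)$-region. We apply Proposition~\ref{key} twice at
$\omega=0$ and subtract. With all matrices taken at $\omega=0$, this gives
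\[
|\chi_{n+1}(0)-\chi_n(0)|\;\|(1+K_WW)\one_X\be_1\|_{\ell^2}
\le C\rho_n^\gamma|X|^{1/2}.
\]
The inverse of $1+K_WW$ is
$1-K_W^{1/2}(1+K_W^{1/2}WK_W^{1/2})^{-1}K_W^{1/2}W$, which has norm at most
$C$. This proves the estimate. The bounds on the limit come from
Lemma~\ref{chi}.
\end{proof}

We fix an infinite set $\mathcal B\subset\NN$ along which
$\chi_\infty(\beta)$ converges to a limit $\chi_\infty$, and we define
\begin{equation}\label{epsdef}
\frac1{\eps-1}:=\frac1{\chi_\infty}-\bar b .
\end{equation}
The right side is finite and at least $\chi^{-1}-b_*>0$. So $1<\eps<\infty$.
Theorem~\ref{main}~(i) will show that $\eps$ does not depend on the choice
of $\mathcal B$.

\subsubsection{Construction of the Macroscopic Response}

Let $d_j\to\infty$ and $J_j:=J_{d_j}$. We say that finite sets $\Lambda_{j,i}$
\textit{approximate} an open set $O_i$ if two conditions hold. First,
$J_j\one_{\Lambda_{j,i}}J_j^*\to\one_{O_i}$ strongly. Second, for each closed
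cube $Q\subset O_i$ we have $\ZZ^3\cap d_jQ\subset\Lambda_{j,i}$ for large $j$.

\begin{theorem}\label{hom}
Let disjoint sets $\Lambda_{j,1},\Lambda_{j,2}$ approximate disjoint open
sets $O_1,O_2$. Let $\beta_j\to\infty$ in $\mathcal B$, and let
$\omega_j\in\frac{2\pi}{\beta_j}\ZZ$ obey $d_j\omega_j\to\xi$. Then, for each
$s\in[0,1]$,
\[
J_jK^s(\omega_j)J_j^*\longrightarrow\cK^s(\xi)\quad\text{strongly.}
\]
\end{theorem}

\begin{proof}
By \eqref{Wlim}, $J_jW^s(\omega_j)J_j^*$ converges strongly to
\[
\mathcal W:=\bar b\,\one_O-M_{11}-M_{22}-sM^\times .
\]
Let $u:=\one_Q\be$, where $Q$ is a closed cube in $O_1$ or in $O_2$. Fix $n$.
For large $j$ there are $n$-regions $X_j\subset d_jQ$ such that
$F_j:=d_j^{-3/2}\one_{X_j}\be$ obeys $J_jF_j\to u$. Since $\omega_j\to0$,
Lemma~\ref{chi} and Theorem~\ref{conv} give
$\limsup_j|\chi_n(\omega_j)-\chi_\infty|\le C\rho_n^\gamma$. We insert this
in Proposition~\ref{key} and use \eqref{covb}. The result is
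\[
\limsup_{j\to\infty}\big\|J_jK^s(\omega_j)J_j^*(1-\chi_\infty\mathcal W)u
-\chi_\infty u\big\|\le C\rho_n^\gamma\|u\| .
\]
The left side does not depend on $n$, so it vanishes.

The functions $u$ span a dense subspace of $L^2(O;\CC^3)$. On this space
$1-\chi_\infty\mathcal W$ is invertible, because $\chi_\infty b_*<1$. Hence
the operators converge there to $(\chi_\infty^{-1}-\mathcal W)^{-1}$, which
equals $\cK^s(\xi)$ by \eqref{epsdef}. On the orthogonal complement they
converge to zero, by the first approximation condition.
\end{proof}

\subsubsection{Proof of Theorem \ref{main}}

It suffices to consider an arbitrary sequence of geometries with
$d_j\to\infty$. For each $j$ we choose $\beta_j\in\mathcal B$ so large that
$\beta_j/d_j\ge j$, and that the right sides of \eqref{en1} and \eqref{en2}
at $\beta_j$ differ from their limits by at most $d_j^{-4}$. We suppress the
index $j$.

\medskip\noindent\textit{Proof of} (i). Let $O_1$ be the unit ball, let
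$O_2=\emptyset$, and let $\omega=0$. The electrostatic field of a uniformly
polarized ball gives $M_{11}\be_1=\frac13\be_1$ at $\xi=0$. So \eqref{en1}
and Theorem~\ref{hom} yield
\[
\frac{\alpha_\Lambda}{|\Lambda|}\longrightarrow
\Big(\frac1{\eps-1}+\frac13\Big)^{-1}=3\,\frac{\eps-1}{\eps+2}.
\]

\medskip\noindent\textit{Proof of} (ii). To pass from strong convergence to
the trace in \eqref{en2}, we write $M_{21}$ as an integral of rank-one
operators. Choose $\eta\in C_c^\infty(\RR^3)$ equal to $0$ near
$\overline{O_1}$ and to $1$ near $\overline{O_2}$. For
$x\in\overline{O_2}$ and $x'\in\overline{O_1}$, Green's formula gives
\[
Y_\xi(x-x')=\int\nabla\eta(y)\cdot\big[Y_\xi(x'-y)\nabla_yY_\xi(x-y)
-Y_\xi(x-y)\nabla_yY_\xi(x'-y)\big]dy .
\]
We apply $\xi^2+\nabla_x\otimes\nabla_{x'}$ and obtain a finite sum
\begin{equation}\label{fact}
M(\xi;x-x')=\sum_a\int\eta_a(y)\,u_a(x-y)\,v_a(x'-y)^T\,dy .
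\end{equation}
Each $\eta_a$ is a first derivative of $\pm\eta$. In each term, one of the
vector fields $u_a,v_a$ is $\nabla Y_\xi$ or $\xi Y_\xi\be_i$, and the other
is a first derivative of such a field. They are therefore bounded by
\begin{equation}\label{decay}
C|x|^{-2}e^{-|\xi||x|/2}\qquad\text{and}\qquad C|x|^{-3}e^{-|\xi||x|/2},
\end{equation}
respectively. Define the lattice vectors
\[
u^d_{a,y}(x):=d^{-3/2}\one_{\Lambda_2}(x)\,u_a(x/d-y),\qquad
v^d_{a,y}(x):=d^{-3/2}\one_{\Lambda_1}(x)\,v_a(x/d-y),
\]
and
\[
I(\xi,s,y):=\mathrm{Re}\sum_a\eta_a(y)\,
\big\la v^d_{a,y},K^s(\xi/d)\,u^d_{a,y}\big\ra_{\ell^2}.
\]
We have $M(\xi/d;dx)=d^{-3}M(\xi;x)$. So \eqref{k3}, \eqref{en2}, and
\eqref{fact} give
\begin{equation}\label{sum}
d\,\Delta E=\frac d\beta\sum_{\xi\in d\,\TT^*}\vartheta(\xi/d)
\int_0^1ds\int I(\xi,s,y)\,dy+o(1).
\end{equation}

The support of $\nabla\eta$ has positive distance from $O$. By \eqref{covb}
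and \eqref{decay}, $|I|\le C'e^{-c|\xi|}$, where $C'$ and $c>0$ may depend on
$O_1$, $O_2$, and $\eta$. By Theorem~\ref{hom}, $I$ converges whenever $\xi$
does. Its limit $I_\infty$ is given by the same expression with $\cK^s(\xi)$,
$\one_{O_2}u_a(\cdot-y)$, and $\one_{O_1}v_a(\cdot-y)$.

By \eqref{fact}, $M^\times$ is trace class and
$\int I_\infty\,dy=\frac12\Tr(M^\times\cK^s)$. Moreover,
\begin{equation}\label{det}
\int_0^1\Tr(M^\times\cK^s)\,ds=\log\det(1+\cK^0M^\times)
=\log\det(1-T_1M_{12}T_2M_{21}).
\end{equation}
The sum in \eqref{sum} is a Riemann sum with spacing $2\pi d/\beta\to0$, and
$\vartheta(\xi/d)\to1$. Dominated convergence shows that $d\,\Delta E$ tends
to $\frac1{4\pi}$ times the integral of \eqref{det} over $\xi\in\RR$. This
proves (ii).

\medskip\noindent\textit{Proof of} (iii). Let $O_1=\{x_3<0\}$ and
$O_2=\{x_3>1\}$. Let $\eta$ be a smooth function of $y_3$ which is $0$ for
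$y_3\le\frac13$ and $1$ for $y_3\ge\frac23$. Then \eqref{fact}, \eqref{sum},
and the bound $|I|\le Ce^{-c|\xi|}$ remain valid. Put $R:=L/d$ and
$y=(y_\parallel,y_3)$. We have to divide \eqref{sum} by $4R^2$.

Suppose $y_\parallel$ has distance $\varrho\ge1$ from the square $[-R,R]^2$.
Then \eqref{decay} gives
\[
|I|\le Ce^{-c|\xi|}\min(\varrho^{-2},R^2\varrho^{-4}).
\]
These points contribute $O(R)$ to \eqref{sum}. The points within distance
$\sqrt R$ of the boundary of the square contribute $O(R^{3/2})$. Both
contributions are negligible.

Now take any sequence of points $y_\parallel$ in the square at distance more
than $\sqrt R$ from its boundary. Translate the plates by a horizontal
lattice vector nearest to $-d\,y_\parallel$. The translated plates
approximate $O_1$ and $O_2$. By Theorem~\ref{hom}, $I$ converges to
$I_\infty(\xi,s,(0,y_3))$. Since the sequence was arbitrary, the convergence
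is uniform in such $y_\parallel$. Consequently,
\[
\frac{d^3\Delta E}{4L^2}\longrightarrow\int_\RR\frac{d\xi}{2\pi}\int_0^1ds
\int I_\infty(\xi,s,(0,y_3))\,dy_3 .
\]
All limiting operators decompose into fibers over the horizontal momentum
$k\in\RR^2$. By Plancherel's theorem and \eqref{fact}, the integral over
$y_3$ is $\frac12(2\pi)^{-2}\int\Tr(M^\times\cK^s)(k)\,d^2k$. Using
\eqref{det} in each fiber, we find that the limit equals
\begin{equation}\label{fiber}
\frac1{2\pi}\int_0^\infty d\xi\int\frac{d^2k}{(2\pi)^2}\,
\log\det\big(1-M_{12}T_2M_{21}T_1\big)(k).
\end{equation}

It remains to compute this determinant for $\xi\ne0$ and $k\ne0$. In the
fiber, convolution with $Y_\xi$ has the kernel
$e^{-\kappa|x_3-x_3'|}/(2\kappa)$. So the range of $M_{12}$ consists of
divergence-free waves $\mathcal E$ proportional to $e^{\kappa x_3}$. They are
spanned by a TE wave, for which $\mathcal E$ is horizontal, and a TM wave,
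for which $\curl\mathcal E$ is horizontal.

Given such a wave, put $\mathcal P:=T_1\mathcal E$ and
$\mathcal E':=\mathcal E-M\mathcal P$. Then
$\mathcal P=(\eps-1)\one_{O_1}\mathcal E'$. Since
$(\curl^2+\xi^2)M=\xi^2$, it follows that
\[
\curl^2\mathcal E'+\xi^2\big(1+(\eps-1)\one_{O_1}\big)\mathcal E'=0 .
\]
Thus $\mathcal E'$ is proportional to $e^{\kappa_\eps x_3}$ in $O_1$, while
$-M\mathcal P$ is proportional to $e^{-\kappa x_3}$ for $x_3>0$. The
horizontal components of $\mathcal E'$ and $\curl\mathcal E'$ are continuous
at $x_3=0$. Hence the reflected wave $-M\mathcal P$ has the polarization of
$\mathcal E$. Its relative amplitude $r$ obeys
\[
\kappa(1-r)=\kappa_\eps(1+r)\ \ \text{(TE)},\qquad
\eps\kappa(1-r)=\kappa_\eps(1+r)\ \ \text{(TM)},
\]
so that $r=r_{\rm TE}$ or $r=r_{\rm TM}$. The same computation applies at
$x_3=1$, and each crossing of the gap gives a factor $e^{-\kappa}$. The
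nonzero eigenvalues of $M_{12}T_2M_{21}T_1$ are therefore
$r_{\rm TE}^2e^{-2\kappa}$ and $r_{\rm TM}^2e^{-2\kappa}$. Inserting them in
\eqref{fiber} proves (iii). \qed

\end{document}
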